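# A maximum principle up to a constant, and the sharp smoothing rate, for the Landau–Coulomb equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that smooth solutions of the homogeneous Landau–Coulomb equation in $\mathbb R^3$ satisfy $\|f(t)\|_\infty\le C_*\|f(0)\|_\infty$ with an absolute constant $C_*$. We also show that, under bounds on mass, energy and entropy alone, the optimal short-time bound for $\|f(t)\|_\infty$ is exactly $t^{-3/2}|\log t|^{-1/4}$. Finally, every probability measure of finite energy other than a Dirac mass is the initial datum of a global classical solution.

## 1. Introduction

Let $\Pi(z)=\mathrm{Id}-z\otimes z/|z|^2$, $A=f*(\Pi/|\cdot|)$ and $a=f*|\cdot|^{-1}$. The Landau–Coulomb equation in $\mathbb R^3$ is
$$\partial_tf=Q(f):=\operatorname{div}(A\nabla f-2f\nabla a)=A:\nabla^2f+8\pi f^2.\tag{1}$$

A *smooth solution* is a solution that is positive for $t>0$ and belongs to $C([0,\infty);L^1_2\cap L^\infty)\cap C^1((0,\infty);\mathcal S)$. Here $\mathcal S$ is the Schwartz space, $L^1_2=L^1(\langle v\rangle^2dv)$ and $\langle v\rangle^2=1+|v|^2$. By Guillen and Silvestre [6, Theorem 1.2 and Section 2], every nonzero continuous $f_0\ge0$ bounded by a Gaussian generates a smooth solution. Mass, momentum and energy are conserved, and $\int f\log f$ is nonincreasing.

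### Previous results

For moderately soft potentials, Gualdani and Guillen [4, Theorem 1.1] proved local $L^\infty$ smoothing at the rate of the heat equation. For the Coulomb potential they proved [4, Theorem 1.2]
$$f(t,v)\le C(1+|v|)^s(1+1/t)^{1+s},\qquad 0<s<1.\tag{2}$$
This requires two unverified hypotheses on the solution: a doubling condition and an $\varepsilon$-Poincaré inequality. Silvestre [10] obtained bounds conditional on a weighted $L^p$ norm with $p>3/2$.

Guillen and Silvestre [6] ruled out blow-up by showing that the Fisher information decreases. Global solutions were then constructed for the following data:

- weighted $L^{3/2}$ data, with smoothing rate $t^{-1}$ [3];
- data in weighted spaces of $H^{-1/2}$ type [7];
- data with finite entropy and five moments (Ji [8]; see also [2]).

Cabrera, Gualdani and Guillen [1] proved the rate $t^{-1-\varepsilon}$ for $\partial_tf=\operatorname{div}(A\nabla f)$ under a moment bound, and asked whether it holds for (1).

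The best unconditional result known to us is due to Xu [11]. Answering a question in [3], it bounds $\sup_{[\tau,T]}\|f(t)\|_\infty$ for smooth solutions in terms of $\tau$, $T$, mass, energy and entropy. That theorem states no rate in $\tau$, and [11] leaves aside existence for rough data.

### New results

**Theorem A.** *There is an absolute constant $C_*$ such that every smooth solution satisfies*
$$\|f(t)\|_\infty\le C_*\|f_0\|_\infty\qquad\text{for all }t\ge0.$$

The constant does not depend on mass, energy, entropy, Fisher information or time. The estimate is invariant under both scalings of (1).

**Theorem B.** *(a) If a smooth solution has $\int f_0=1$, $\int|v|^2f_0\le E$ and $\int f_0\log f_0\le H$, then*
$$\|f(t)\|_\infty\le C(E,H)\left(1+\frac{t^{-3/2}}{\log^{1/4}(e+1/t)}\right)\qquad\text{for all }t>0.$$

*(b) There are absolute constants $E,H,c>0$ such that, for every small $t>0$, some solution as in (a) satisfies*
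$$\sup_{|v|^2\le\log(1/t)}f(t,v)\ge \frac{c\,t^{-3/2}}{\log^{1/4}(1/t)}.$$
*If $f_0$ is also required to be supported in $B_6$, one can still achieve $\|f(t)\|_\infty\ge c\,t^{-3/2}/\log(1/t)$.*

Thus (2) holds unconditionally, with a constant controlled by mass, energy and entropy, exactly when $s\ge1/2$. In that range the velocity weight is unnecessary. Part (b) also answers the question of [1] in the negative.

**Theorem C.** *(a) Suppose that a smooth solution has $\int f_0=1$, $\int|v|^2f_0\le E$ and $\sup_v\int_{B_{2\ell}(v)}f_0\le1-2\theta$ for some $\ell,\theta>0$. Then*
$$\|f(t)\|_\infty\le C(E,\ell,\theta)(1+t^{-3/2})\qquad\text{for all }t>0.$$

*(b) Let $f_{\rm in}$ be a probability measure with finite second moment that is not a Dirac mass. Then (1) has a classical solution on $(0,\infty)\times\mathbb R^3$ that converges weakly to $f_{\rm in}$ as $t\to0$. It conserves mass, momentum and energy, and satisfies $\|f(t)\|_\infty\le C(f_{\rm in})(1+t^{-3/2})$.*

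We treat only the Coulomb potential in dimension three. We make no claim about uniqueness for rough data or about the regularity of arbitrary weak solutions.

### Method

The main step is Proposition 9. It says that a peak comparable in height to the maximum of $f$ over a long preceding time interval must be isolated from the remaining mass. It follows from a localized Fisher information inequality with absolute constants.

The lifting to $\mathbb R^6$ and the inequality (9) on the sphere come from [6]. The use of Fisher dissipation to control $\nabla^2\log f$ comes from [8]. A weighted lifted identity and a splitting into near and far pairs appear in [11], where the errors are controlled by energy and entropy. We use instead the ellipticity estimates of Lemma 2, which require no bounds on $f$.

## 2. Preliminaries

Constants $c,C$ are absolute unless stated otherwise, and matrix norms are Frobenius norms. A star denotes evaluation at $w$. We write
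$$z=v-w,\quad n=z/|z|,\quad y=\tfrac12(v+w),\quad \Pi=\Pi(z),\quad F=ff_*.$$
Let $\lambda(v)\le a(v)$ be the smallest eigenvalue of $A(v)$.

If $f$ solves (1), then for all $h,r>0$ so does
$$h^{-1}f(t_0+t/h,\ v_0+rv).\tag{3}$$
This rescaling divides $a$ by $hr^2$. Splitting the convolution at the optimal radius gives
$$\big\|g*|\cdot|^{-1}\big\|_\infty\le C\|g\|_\infty^{1/3}\|g\|_1^{2/3}.\tag{4}$$
The weak form of $Q$ is
$$\int\phi\,Q(f)=\frac12\iint\frac F{|z|}\mathcal L\phi,\qquad \mathcal L\phi=\Pi:(\nabla^2\phi+\nabla^2\phi_*)-4\frac{z\cdot(\nabla\phi-\nabla\phi_*)}{|z|^2}.\tag{5}$$
In particular $|\mathcal L\phi|\le C\|\nabla^2\phi\|_\infty$.

For $R>0$ set
$$\varrho=\sqrt{R^2+|v|^2},\quad\chi=\frac{R^2}{\varrho^2},\quad U=\int\frac f\varrho,\quad m=\int\chi f,\quad\mathcal A=\sup_v\frac a{\varrho^2}.$$
We add a subscript $R$ when needed. Note that $m\le RU$. In the next two lemmas, $f$ is smooth and positive, and $f$ and its derivatives are $O(\langle v\rangle^{-10})$.

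**Lemma 1.**

(a) *For $k>0$, $\ |\int\varrho^{-k}Q(f)|\le C_k\mathcal A\int\varrho^{-k}f$.*

(b) *If $f\le2$, then $\mathcal A\le C(U^{2/3}R^{-4/3}+UR^{-2})$ and $\mathcal A\le C(m^{2/3}+U)R^{-2}$.*

(c) *For every $v$, $\ \int f_*\varrho_*^{-2}|z|^{-1}dw\le5\mathcal A$.*

*Proof.* (a) Let $\varrho_-=\min(\varrho,\varrho_*)$. Then $|\mathcal L\varrho^{-k}|\le C_k\varrho_-^{-k-2}$, by the mean value theorem if $|z|\le\varrho_-/2$ and by the triangle inequality otherwise. So (5) gives $|\int\varrho^{-k}Q|\le C_k\int fa\varrho^{-k-2}$.

(b) Where $|z|>\varrho$ we have $\varrho_*\le2|z|$, so this region contributes at most $2U$ to $a(v)$. The region $|z|\le\varrho$ has mass at most $\min(2\varrho U,\,4\varrho^2m/R^2)$. Apply (4) to it.

(c) The region $\varrho_*\ge\varrho/2$ contributes at most $4a/\varrho^2$. Elsewhere $|z|\ge\varrho_*\ge|w|$, and the contribution is at most $a(0)/R^2$. ∎

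**Lemma 2.**

(a) *For every $s>0$, $\ \int_{B_s}f/\lambda\le2s$. Consequently $\int\chi f/\lambda\le\pi R$.*

(b) *The function $\mathfrak b(v)=\int\chi_*f_*|z|^{-2}dw$ satisfies*
$$\mathfrak b(v)^2\le4\lambda(v)\int\frac{|\nabla(\chi f)(w)|^2}{f_*|z|}\,dw.$$

*Proof.* (a) For $\omega\in S^2$, let $f_\omega(p)$ be the integral of $f$ over the plane $\{w\cdot\omega=p\}$. Since $\Pi/|z|=\nabla^2|z|$ and $|z|=\frac1{2\pi}\int_{S^2}|z\cdot\omega|\,d\omega$, we have
$$A(v)=\frac1\pi\int_{S^2}\omega\otimes\omega\,f_\omega(v\cdot\omega)\,d\omega.$$
For a unit vector $e$, Cauchy–Schwarz gives
$$4\pi^2=\Big(\int_{S^2}|e\cdot\omega|\,d\omega\Big)^2\le\pi\,(Ae\cdot e)\int_{S^2}\frac{d\omega}{f_\omega(v\cdot\omega)}.$$
So $1/\lambda(v)$ is at most the average of $1/f_\omega(v\cdot\omega)$ over $S^2$. For each $\omega$, integrating plane by plane gives $\int_{B_s}f(v)/f_\omega(v\cdot\omega)\,dv\le2s$. This proves the first bound. The second follows by writing $\chi$ as a superposition of indicators of balls.

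(b) Let $e$ be a unit eigenvector for $\lambda(v)$. The field
$$W(z)=|z|^{-1}\big(3|\Pi e|^2n-(n\cdot e)\Pi e\big)$$
satisfies $\operatorname{div}W=2|z|^{-2}$ and $|W|\le4|\Pi e|/|z|$. Integration by parts gives $\mathfrak b\le2\int|\nabla(\chi f)(w)|\,|\Pi e|\,|z|^{-1}dw$. Now use Cauchy–Schwarz and $\int f_*|\Pi e|^2|z|^{-1}dw=\lambda(v)$. ∎

The next lemma is a De Giorgi estimate that assumes no lower bound on $\lambda$. As in the mixed Nash inequality of [11], the surrounding mass controls two directions and the nonlinear diffusion controls the third.

**Lemma 3.** *There are absolute $\tau_0,c_0>0$ with the following property. Let $f$ be a positive Schwartz solution on $[-\tau_0,0]$ with $f\le1$, $f(0,0)\ge1/2$ and $a(0,0)=1$. Then at some time in $[-\tau_0,0]$,*
$$U_1\le2\qquad\text{and}\qquad|\{f>1/4\}\cap B_1|\ge c_0.\tag{6}$$

*Proof.* Since $\int_{B_{1/4}}f/|v|\le\pi/8$, we have $1/10\le U_1(0)\le1$. By Lemma 1(a,b), we can fix $\tau_0$ so that $1/20\le U_1\le2$ and $\mathcal A_1\le C$ on $[-\tau_0,0]$. Let $B=B_{1/20}$. Using $|\nabla a|\le4\pi+a$, we get on this time interval
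$$|A|+|\nabla a|\le C\ \text{ on }B,\qquad\int_{|w|>1/10}\frac{f_*}{\langle w\rangle}\,dw\ge\frac1{40}.$$

We claim that every Lipschitz $g$ that is supported in $B$ and vanishes on $\{f\le1/4\}$ satisfies
$$\|g\|_3^2\le C\int A\nabla g\cdot\nabla g.\tag{7}$$
Fix $w$ with $|w|>1/10$. On each sphere $\Sigma$ centred at $w$, the function $g$ is supported in a cap of angular radius $\pi/6$. The two-dimensional Gagliardo–Nirenberg inequality therefore gives
$$\int_\Sigma|g|^3\le C\int_\Sigma|g|\int_\Sigma|\Pi\nabla g|^2.$$
Integrating outward along rays gives $\int_\Sigma|g|\le\|\nabla g\|_1$. Hence $\|g\|_3^3\le C\|\nabla g\|_1\int|\Pi\nabla g|^2dv$. Integrate this against $f_*/\langle w\rangle$ and use $|z|\le2\langle w\rangle$ to obtain
$$\|g\|_3^3\le C\|\nabla g\|_1\int A\nabla g\cdot\nabla g.$$
By Lemma 2(a),
$$\|\nabla g\|_1^2\le4\int_B\frac f\lambda\int\lambda|\nabla g|^2\le C\int A\nabla g\cdot\nabla g.$$
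This proves (7).

Now set
$$k_j=\tfrac13-\tfrac1{12}2^{-j},\quad s_j=\tfrac12(1+2^{-j}),\quad Z_j=(-s_j\tau_0,0]\times s_jB,\quad N_j=|\{f>k_j\}\cap Z_j|.$$
Let $\eta$ be a cutoff for $Z_j$ that equals $1$ on $Z_{j+1}$ and has first derivatives $O(2^j)$. Put $u=(f-k_j)_+$ and $g=\eta u$. Testing (1) with $\eta^2u$ and using $\Delta a=-4\pi f$ gives
$$\frac12\frac d{dt}\int g^2+\int A\nabla g\cdot\nabla g\le\int u^2(\eta\,\partial_t\eta+A\nabla\eta\cdot\nabla\eta+2\eta\nabla\eta\cdot\nabla a)+8\pi\int\eta^2uf^2.$$
With (7), this yields $\sup_t\|g\|_2^2+\int\|g\|_3^2\,dt\le C4^jN_j$. Since $\int g^{8/3}\le\|g\|_3^2\|g\|_2^{2/3}$, we get $N_{j+1}\le C^{j+1}N_j^{4/3}$.

If $N_0$ were below an absolute threshold, then $N_j\to0$ and $f(0,0)\le1/3$, a contradiction. So $N_0\ge c$, and (6) follows. ∎

## 3. Localized Fisher information and entropy

Call $f$ *admissible* if it is smooth and positive, $f=O(\langle v\rangle^{-10})$, and every derivative of $\log f$ of positive order is bounded. Write
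$$\xi=\nabla\log f,\quad M=\nabla^2\log f,\quad\delta=\xi-\xi_*,\quad\sigma=\xi+\xi_*,\quad\mu=\frac{z\cdot\delta}{|z|^2}.$$
Let $M^\circ$ be the traceless part of $M$, and let $\nu$ be the middle eigenvalue of $M$. Define
$$I=\int\chi f|\xi|^2,\qquad J=I+\frac m{R^2},\qquad\mathcal D=\iint\frac{\chi F}{|z|}\,|\Pi(M-\mu\,\mathrm{Id})|^2.$$

**Lemma 4.** *We have $\ \iint\chi F|z|^{-1}(\nu-\mu)^2\le\mathcal D\ $ and $\ \int\chi f\lambda|M^\circ|^2\le C\mathcal D$.*

*Proof.* Let $\nu_1\le\nu_2\le\nu_3$ be the eigenvalues of $M(v)$, with orthonormal eigenvectors $u_i$, and let $s_i=|\Pi u_i|^2$. Then
$$|\Pi(M-\mu\,\mathrm{Id})|^2=\sum_i(\nu_i-\mu)^2s_i,\qquad s_i\le1\le s_i+s_j\quad(i\ne j).$$
At least two of the numbers $|\nu_i-\mu|$ are at least $|\nu_2-\mu|$. This gives the first inequality.

For the second, suppose that $G=\nu_3-\nu_2\ge\nu_2-\nu_1$; the other case is symmetric. Then $G\ge c|M^\circ|$. Either $|\nu_3-\mu|\ge G/2$, or both other eigenvalues are at distance at least $G/2$ from $\mu$. In both cases the sum is at least $G^2s_3/4$. Finally, $\int f_*s_3|z|^{-1}dw=Au_3\cdot u_3\ge\lambda$. ∎

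**Proposition 5.** *For admissible $f$ and every $R>0$, the derivative of $J$ in the direction $Q(f)$ satisfies*
$$J'(f)Q(f)\le-c\mathcal D+C\mathcal AJ.$$

*Proof.* By (3) we may take $R=1$. By Lemma 1(a) it suffices to treat $I$. We have $|\nabla\chi|\le C\chi^{3/2}$ and $|\nabla^2\chi|\le C\chi^2$. By Lemma 1(c),
$$\mathcal R:=\iint\frac F{|z|}\chi(\chi+\chi_*)(1+|\xi|^2)\le6\mathcal AJ.$$

*Step 1: an identity.* Let $e_1,e_2,e_3$ be the standard basis, and set
$$Y_j=|z|^{-1/2}(e_j\times n)\cdot(\nabla_v-\nabla_w),\qquad q_j=(e_j\times n)\cdot\delta,\qquad p_j=Y_j\log F=|z|^{-1/2}q_j.$$
Then $Q(f)=\int\sum_jY_j^2F\,dw$. Put $\mathcal I(G)=\iint\chi(v)|\nabla_vG|^2/G$. Since $\nabla_v\log F$ depends only on $v$,
$$I'(f)Q(f)=\sum_j\mathcal I'(F)Y_j^2F.$$

The flow $\Phi_s$ of $Y_j$ preserves $y$, $|z|$ and Lebesgue measure. We compute the second derivative of $\mathcal I(F\circ\Phi_s)$ at $s=0$ in two ways. The chain rule gives
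$$\mathcal I'(F)Y_j^2F+2\iint\chi F|\nabla_vp_j|^2.$$
Changing variables by $\Phi_s$ gives $\iint F\,\mathsf Y_j^2(\chi|\xi|^2)$. Here $\mathsf Y_j$ is the cotangent lift of $Y_j$, that is, the Hamiltonian vector field of $p_j$ with $(v,w,\xi,\xi_*)$ treated as independent variables:
$$\mathsf Y_jv=-\mathsf Y_jw=|z|^{-1/2}e_j\times n,\qquad\mathsf Y_j\xi=-\mathsf Y_j\xi_*=|z|^{-3/2}\big(e_j\times\delta+\tfrac32q_jn\big).$$
To justify this, work on the invariant sets $\{1/N<|z|<N,\ |y|<N\}$ and let $N\to\infty$. Since $\delta=O(|z|)$, all integrands are $O(|z|^{-2})$ near the diagonal.

Using $\mathsf Y_j|z|=\mathsf Y_jq_j=0$ and $\sum_jq_j\,e_j\times n=\Pi\delta$, we find
$$\sum_j\mathsf Y_j^2v=-\frac{4n}{|z|^2},\qquad\sum_j\mathsf Y_j^2\xi=\frac{6\Pi\delta-4\delta}{|z|^3},\qquad\sum_j|\mathsf Y_j\xi|^2=\frac{2|\delta|^2-\frac34|\Pi\delta|^2}{|z|^3}.$$
Define
$$d_0=|z|^{-3}|\Pi\delta|^2,\qquad d_1=\sum_j|\nabla_vp_j|^2,\qquad d_2=\sum_j|\nabla_wp_j|^2.$$
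We obtain $I'(f)Q(f)=\iint F(\Theta-2\chi d_1)$, where
$$\begin{aligned}\Theta={}&\tfrac92\chi d_0+\chi|z|^{-3}\sigma\cdot(6\Pi\delta-4\delta)+|z|^{-1}(\Pi:\nabla^2\chi)|\xi|^2\\&+|z|^{-2}\big[4(n\times\nabla\chi)\cdot(\delta\times\xi)+6(\nabla\chi\cdot\Pi\delta)(n\cdot\xi)-4(n\cdot\nabla\chi)|\xi|^2\big].\end{aligned}\tag{8}$$

The vector $p=(p_j)$ equals $|z|^{-3/2}z\times\delta$, and $\delta=\mu z+\Pi\delta$. Therefore
$$\partial_{v_k}p=|z|^{-1/2}\,n\times(M-\mu\,\mathrm{Id})e_k+O(d_0^{1/2}).$$
It follows that $\mathcal D\le C\mathcal D_0$, where $\mathcal D_0:=\iint\chi F(d_0+d_1)$.

*Step 2: far pairs.* Let $\psi=\psi_0(|z|/\langle y\rangle)$, where $\psi_0$ is a smooth cutoff equal to $1$ on $[0,1/10]$ and to $0$ on $[1/5,\infty)$. On the support of $1-\psi$ we have $|z|^{-2}\le121\min(\chi,\chi_*)$. There (8) gives
$$|\Theta|+\chi d_0\le C|z|^{-1}\big(\chi^2|\xi|^2+\chi\chi_*|\xi_*|^2\big).$$
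Thus
$$\iint(1-\psi)F(\Theta-2\chi d_1)\le-\iint(1-\psi)\chi F(d_0+d_1)+C\mathcal R.$$

*Step 3: near pairs.* Put $\bar\chi=\chi(y)$ and $g=\nabla\chi(y)$. On the support of $\psi$, both $\chi/\bar\chi$ and $\chi_*/\bar\chi$ lie in $[3/4,5/4]$. Symmetrize (8) in $v$ and $w$, and expand $\chi$ about $y$. This gives
$$\Theta^{\rm sym}=\tfrac92\bar\chi d_0+|z|^{-2}\sigma\cdot K\delta+O\big(|z|^{-1}\bar\chi^2(|\xi|^2+|\xi_*|^2)\big),$$
where the matrix $K=K(n,g)$ is defined by
$$\sigma\cdot K\delta=(n\cdot g)\,\sigma\cdot(3\Pi\delta-4\delta)+2(n\times g)\cdot(\delta\times\sigma)+3(g\cdot\Pi\delta)(n\cdot\sigma).$$
We use only that $K$ is linear in $g$, with coefficients that are bounded functions of $n$.

Let $\Omega_j=(e_j\times n)\cdot\nabla_{S^2}$. Guillen and Silvestre [6] (see also [8, Section 2.3]) proved that every smooth, positive, even function $G$ on $S^2$ satisfies
$$\sum_{i,j}\int_{S^2}G\,(\Omega_i\Omega_j\log G)^2\ge\frac{19}4\sum_j\int_{S^2}G\,(\Omega_j\log G)^2.\tag{9}$$
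For fixed $y$ and $|z|$, the function $F$ is even in $n$, and $p_j=2|z|^{-3/2}\Omega_j\log F$. Hence
$$d_0=4|z|^{-5}\sum_j(\Omega_j\log F)^2,\qquad d_1+d_2\ge2\sum_j|\nabla_zp_j|^2\ge8|z|^{-5}\sum_{i,j}(\Omega_i\Omega_j\log F)^2.$$
So $\int F(d_1+d_2)\,dn\ge\frac{19}2\int Fd_0\,dn$. Since $\psi\bar\chi$ does not depend on $n$,
$$\iint\psi\bar\chi F\big(\tfrac92d_0-\tfrac34(d_1+d_2)\big)\le-\tfrac14\iint\psi\bar\chi F(d_0+d_1+d_2).$$
The symmetrization of $2\chi d_1$ is $\chi d_1+\chi_*d_2\ge\frac34\bar\chi(d_1+d_2)$. Together with Step 2, we conclude that
$$I'(f)Q(f)\le-\tfrac15\mathcal D_0+\mathcal E+C\mathcal R,\qquad\mathcal E:=\iint\psi F|z|^{-2}\sigma\cdot K\delta.\tag{10}$$

*Step 4: the term $\mathcal E$.* Write $K=K'+\frac12(\operatorname{tr}K)\Pi$, so that $K'$ is traceless. The second summand contributes at most
$$C\iint\psi F\bar\chi^{3/2}|z|^{-2}|\sigma||\Pi\delta|\le C(\mathcal R\mathcal D_0)^{1/2}.$$

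For the first summand, use the coordinates $(y,z)$, in which $F\sigma=\nabla_yF$ and $\nabla_y\delta=M-M_*$. Integrating by parts in $y$ and using $\operatorname{tr}K'=0$, we see that its contribution is
$$-\iint F|z|^{-2}\big[\psi K':(M^\circ-M_*^\circ)+\operatorname{div}_y(\psi K')\cdot\delta\big].$$
We have $|K'|\le C\bar\chi^{3/2}$ and $|\nabla_y(\psi K')|\le C\bar\chi^2$. By symmetry, this contribution is bounded by
$$C\int f\,\mathfrak b\,\big(\chi^{1/2}|M^\circ|+\chi|\xi|\big).$$
Lemma 2(b) gives $\int f\mathfrak b^2/\lambda\le C\mathcal R$. Lemma 4 and $\lambda\le a$ give
$$\int f\lambda\big(\chi|M^\circ|^2+\chi^2|\xi|^2\big)\le C\mathcal D_0+\mathcal R.$$
By Cauchy–Schwarz, $|\mathcal E|\le C\mathcal R^{1/2}(\mathcal D_0+\mathcal R)^{1/2}$. Insert this in (10) and apply Young's inequality. ∎

The dissipation $\mathcal D$ vanishes on every Maxwellian, however narrow. A lower bound for it must therefore measure how spread out $f$ is. Set
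$$\Lambda(v)=\int\frac{|z|f_*}{(\varrho+\varrho_*)^2}\,dw,\qquad P=\int_{\{\varrho\le R^{5/4}\}}\frac{\chi f}\Lambda.$$

**Lemma 6.** *If $f$ is admissible, $f\le2$, $R\ge1$ and $U\le5$, then*
$$J\le CR^{-1/12}+C\big[(R+P)(\mathcal D+\mathcal AJ)\big]^{1/2}.$$

*Proof.* We have $I=\int f\Delta\chi-\int\chi f\operatorname{tr}M$ and $m\le5R$. Therefore
$$J\le\frac CR+3\int\chi f|M^\circ|+3\int\chi f|\nu|.$$
Lemmas 2(a) and 4 give $\int\chi f|M^\circ|\le C(R\mathcal D)^{1/2}$.

Next, $|z|\le\varrho+\varrho_*$ and $|\nu|\le|\nu-\mu|+|\delta|/|z|$. By Lemmas 4 and 1(c),
$$\int\chi f\Lambda\nu^2\le2\mathcal D+2\iint\frac{R^2F|\delta|^2}{\varrho^2\varrho_*^2|z|}\le C(\mathcal D+\mathcal AJ).$$
So the region $\varrho\le R^{5/4}$ contributes at most $C[P(\mathcal D+\mathcal AJ)]^{1/2}$ to $\int\chi f|\nu|$.

For the remaining region, take $D=2^kR^{5/4}$ with $k\ge0$. Let $S=\{D<\varrho\le2D\}$ and $m_S=\int_Sf\le10D$. By Cauchy–Schwarz and (4),
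$$\begin{aligned}m_S\int_Sf|\nu|&\le\iint_{S\times S}F\Big(|\nu-\mu|+\frac{|\delta|}{|z|}\Big)\\&\le m_S\Big(4D\iint_{S\times S}\frac{F(\nu-\mu)^2}{|z|}\Big)^{1/2}+Cm_S^{7/6}\Big(\int_Sf|\xi|^2\Big)^{1/2}.\end{aligned}$$
On $S$ the weight $\chi$ is comparable to $R^2/D^2$. Hence
$$\int_S\chi f|\nu|\le CR\big(D^{-1/2}\mathcal D^{1/2}+D^{-5/6}J^{1/2}\big).$$
The sum over $k$ is at most $C(R\mathcal D)^{1/2}+CR^{-1/24}J^{1/2}$. Young's inequality finishes the proof. ∎

**Lemma 7.** *For admissible $f$, $\ \int\chi\log f\;Q(f)\le C\mathcal A\int\chi f(1+\log^2f)$.*

*Proof.* Put $\eta=R/\varrho$ and $\zeta=\eta\xi-\eta_*\xi_*$, so that $\eta\delta=\zeta-(\eta-\eta_*)\xi_*$. The left side equals $-\iint F|z|^{-1}\Pi(\eta\delta)\cdot(\eta\xi+2\log f\,\nabla\eta)$. After symmetrization this is
$$\begin{aligned}&-\iint\frac F{|z|}\Big(\tfrac12|\Pi\zeta|^2+2\log f\;\Pi\zeta\cdot\nabla\eta\Big)\\&\quad+\frac12\iint\frac{(\eta-\eta_*)^2}{|z|}\,\Pi\nabla f_*\cdot\nabla f+2\iint\frac{\eta-\eta_*}{|z|}\,f\log f\;\Pi\nabla f_*\cdot\nabla\eta.\end{aligned}$$
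The first integral is at most $2\int af\log^2f\,|\nabla\eta|^2$. Integrate the second by parts in both $v$ and $w$, and the third in $w$. We have
$$|\nabla\eta|+|\nabla\eta_*|+\frac{|\eta-\eta_*|}{|z|}\le2R(\varrho^{-2}+\varrho_*^{-2}).$$
By Young's inequality and symmetry, every resulting term is at most $C\int afR^2\varrho^{-4}(1+\log^2f)$. ∎

**Application to solutions.** Let $f$ be a positive Schwartz solution on a compact time interval. Put $\omega=\langle v\rangle^{-10}$. Then $f_\varepsilon=f+\varepsilon\omega$ is admissible. By the nondivergence form of (1),
$$\partial_tf_\varepsilon=Q(f_\varepsilon)+q_\varepsilon,\qquad|q_\varepsilon|+|\nabla q_\varepsilon|\le C_f\,\varepsilon\omega.$$
The extra term in $\frac d{dt}J(f_\varepsilon)$ is bounded by
$$C_{f,R}\int\varepsilon\omega\big(1+|\nabla\log f_\varepsilon|^2\big)\le C_{f,R}\Big(\varepsilon+\int\frac{\varepsilon\omega}{f_\varepsilon}\frac{|\nabla f|^2}f\Big).$$
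The Fisher information is bounded by Schwartz seminorms [6, Section 2]. So this term tends to $0$ in $L^1(dt)$ by dominated convergence. The extra term $\int\chi q_\varepsilon\log f_\varepsilon$ in the entropy is $O(\varepsilon|\log\varepsilon|)$. In particular, the time-integrated form of Lemma 7 holds for $f$.

## 4. Peaks are isolated

A *normalized peak of duration $T$* is a positive Schwartz solution on $[-T,0]$ that satisfies $f\le1$ throughout and satisfies (6) at time $0$. Fix such a solution.

For $R\ge1$, let $m_k=\int\chi^kf$, so that $m_1=m$, and define
$$x=1-\frac{m_2}{m_1},\qquad V=\frac{m_3}{m_1}-\Big(\frac{m_2}{m_1}\Big)^2.$$
Thus $1-x$ and $V$ are the mean and variance of $\chi$ under the probability density $\chi f/m$.

At time $0$ we have $U\le2$ and $c\le m\le2R$. Put $\tau_R=\kappa R^{4/3}$, and define $R_T$ by $\tau_{R_T}=T$. By Lemma 1(a,b), we can fix the absolute constant $\kappa>0$ so that, for $1\le R\le R_T$ and $t\in[-\tau_R,0]$,
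$$U\le4,\qquad\mathcal A+|\partial_tV|\le CR^{-4/3},\qquad\tfrac12\le\frac{m(t)}{m(0)}\le2,\qquad|x(t)-x(0)|\le\tfrac18.\tag{11}$$

**Lemma 8.** *There is an absolute $R_0$ such that, for $R_0\le R\le R_T$,*
$$\int_{-\tau_R}^0\frac{dt}{R+P(t)}\le C.$$

*Proof.* We work with $f_\varepsilon$ for small $\varepsilon$. It satisfies $f_\varepsilon\le2$, $U\le5$ and $\int_{-\tau_R}^0\mathcal A\,dt\le C$. Hardy's inequality and (6) give, at time $0$,
$$c\le\int\frac{\chi f_\varepsilon}{|v|^2}\le4\int\big|\nabla\sqrt{\chi f_\varepsilon}\big|^2\le8J(0).$$
Proposition 5 gives $\dot J\le-c\mathcal D+C\mathcal AJ+o(1)$, where the error tends to $0$ in $L^1(dt)$. By Gronwall's inequality, $J\ge c_1$ on $[-\tau_R,0]$ for an absolute $c_1>0$.

For $R\ge R_0$, the term $CR^{-1/12}$ in Lemma 6 is at most $c_1/2$. Hence $\mathcal D\ge cJ^2/(R+P)-\mathcal AJ$, and
$$\frac d{dt}\frac1J\ge\frac c{R+P}-C\mathcal A-o(1).$$
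Integrate over $[-\tau_R,0]$ and let $\varepsilon\to0$, using $P(f_\varepsilon)\to P(f)$. ∎

**Proposition 9.** *There is an absolute $T_0$ such that every normalized peak of duration $T\ge T_0$ has the following properties.*

(i) *At time $0$, $\ m_R\le C$ and $x_R\le CR^{-1/24}$ for all $1\le R\le R_T$.*

(ii) *At some time in $[-T,0]$, $\ \int_{|w|>2R_T}f_*/|w|\,dw\le C/T$.*

*Proof.* When $R=1$, we have $|\chi-\chi_*|\le2|z|/(\varrho\varrho_*)$ and $\varrho+\varrho_*\le2\varrho\varrho_*$. Hence
$$\chi_*|\chi-\chi_*|\le\frac{8\varrho|z|}{(\varrho+\varrho_*)^2}.$$
This inequality is scale invariant, so it holds for every $R$. Since $|\chi-\chi_*|\le1$, it gives
$$8\varrho\Lambda(v)\ge\int\chi_*f_*|\chi_*-\chi(v)|\,dw\ge mV.\tag{12}$$

(i) By (12), $R+P\le CR^{5/4}/V$. Lemma 8 then gives $\int_{-\tau_R}^0V\,dt\le CR^{5/4}$. By (11), $V\ge V(0)/2$ on a subinterval of length $cV(0)R^{4/3}$. Therefore
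$$V_R(0)\le CR^{-1/24}\qquad(R_0\le R\le R_T).$$

Now fix the time $0$ and vary $R$. From $R\,\partial_R\chi=2\chi(1-\chi)$ we get
$$R\,\partial_R\log m=2x,\qquad R\,\partial_Rx=4V-2x(1-x).\tag{13}$$
Choose an absolute $R_1\ge R_0$ such that $4V\le1/8$ for $R_1\le R\le R_T$. If $x>3/4$ on all of $[R_1,R_2]$, then
$$c(R_2/R_1)^{3/2}\le m_{R_2}\le2R_2.$$
This is false for a sufficiently large absolute $R_2$. We take $T_0$ large enough that $R_T\ge R_2$.

So $x\le3/4$ somewhere in $[R_1,R_2]$. At $x=3/4$, (13) gives $R\,\partial_Rx<0$. Hence $x\le3/4$ on $[R_2,R_T]$, and there
$$R\,\partial_Rx\le-\tfrac12x+CR^{-1/24}.$$
It follows that $x\le CR^{-1/24}$. The first equation in (13) then gives $m\le C$. For $R\le R_2$ both bounds are trivial.

(ii) Take $R=R_T$ and set $\beta(t)=\int_{|w|>2R}f_*/|w|\,dw$. If $T_0$ is large, (i) and (11) give $m\le C$ and $x\le1/4$ on $[-T,0]$.

For $|v|\le R$, the definition of $\Lambda$ gives $\Lambda\ge\beta/8$. For $|v|\ge R$ we have $\chi\le1/2$, so the first inequality in (12) gives $\varrho\Lambda\ge m/32$. Thus
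$$R+P\le\frac C\beta+CR^{5/4}\le\frac C\beta+CT^{15/16}.$$
By Lemma 8, $R+P\ge cT$ at some time. For large $T_0$ this forces $\beta\le C/T$ at that time. ∎

## 5. Proof of Theorem A

By continuity at $t=0$, it suffices to start from a time $s>0$. Suppose that $\|f\|_\infty$ reaches $h=\|f(s)\|_\infty/\varepsilon$, where $\varepsilon<1$. Let $t_0>s$ be the first time this happens, and let $f(t_0,v_0)=h$. We must bound $\varepsilon$ from below by an absolute constant.

Evaluating (1) at a maximum point gives $\frac d{dt}\|f\|_\infty\le8\pi\|f\|_\infty^2$. Hence $h(t_0-s)\ge(\varepsilon^{-1}-1)/(8\pi)$.

Rescale by (3) with $r^2=a(t_0,v_0)/h$, and move the origin of time to the time given by Lemma 3. If $\varepsilon$ is small, we obtain a normalized peak, still called $f$, of duration $T\ge T_0$ and with $\|f(-T)\|_\infty=\varepsilon$. Take $R=R_T$; we may assume $R\ge3$. By Proposition 9(i), (11) and the second bound in Lemma 1(b),
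$$c\le m\le C,\qquad U\le4,\qquad\mathcal A\le CR^{-2}\qquad\text{on }[-T,0].$$

Let $S(t)=\int\chi f(1-\log f)$. Then
$$S(-T)\ge c\log(1/\varepsilon).\tag{14}$$
Distinguishing whether $f\ge\langle v\rangle^{-8}$ or not, we have
$$f|\log f|^j\le C\big(f\log^j\langle v\rangle+\langle v\rangle^{-4}\big),\qquad j=1,2.\tag{15}$$
For $|v|\ge R^4$ we also have $\chi\log^2\langle v\rangle\le C/\varrho$. Therefore $\int\chi f(1+\log^2f)\le C\log^2R$ on $[-T,0]$. Since $T=\kappa R^{4/3}$, Lemma 7 gives
$$S(-T)\le S(0)+CTR^{-2}\log^2R\le S(0)+C.$$

It remains to bound $S(0)$. By (15), it is enough to bound $\int\chi f\log\langle v\rangle$ at time $0$. Proposition 9(i) says that
$$\int\chi_D(1-\chi_D)f=m_Dx_D\le CD^{-1/24}\qquad(1\le D\le R).$$
We split the integral into three regions.

- Each annulus $D\le|v|\le2D$ with $1\le D\le R$ has mass at most $CD^{-1/24}$. Summing over dyadic $D$, the region $|v|\le R$ contributes at most $C$.
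- On $R\le|v|\le R^4$ we have $\chi\le2\chi(1-\chi)$. This region contributes at most $CR^{-1/24}\log R$.
- The region $|v|\ge R^4$ contributes at most $CU$.

Thus $S(0)\le C$, and (14) gives $\log(1/\varepsilon)\le C$. ∎

## 6. The smoothing estimates

In this section constants may depend on $E,\ell,\theta$. We use the nonconcentration condition
$$\sup_v\int_{B_\ell(v)}f(t)\le1-\theta.\tag{16}$$

**Lemma 10.** *Let $f$ be a smooth solution with mass $1$ and $\int|v|^2f\le E$. Let $0<t_0\le1$ and $\mathcal T=[2t_0/3,t_0]$. Suppose that (16) and $f\le h$ hold on $\mathcal T$, and that $f(t_0,v_0)\ge h/2$ for some $v_0$. Then either $h\le C/t_0$, or*
$$h\,t_0^{3/2}\le C\sup_{t\in\mathcal T}\Big(\int_{\{f(t)>h/4\}}f(t)\Big)^{1/4}.$$

*Proof.* Assume that $ht_0$ is large, so that $h$ is large too. Let $\tau=\min(t_0/3,\,h^{-3/5})$. Then $h\tau\ge2(T_0+\tau_0)$.

Rescale $f$ on $[t_0-\tau,t_0]$ by (3), with $r^2=a(t_0,v_0)/h$. Lemma 3 produces a normalized peak of duration $T\in[h\tau/2,h\tau]$. Put $\alpha=hr^3$. In the original variables, (6) says that at some time in $\mathcal T$,
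$$\int_{\{f>h/4\}\cap B_r(v_0)}f\ge\frac{c_0\alpha}4.\tag{17}$$
The mass bound gives $\alpha\le C$ and $r\le Ch^{-1/3}\le1$. The energy bound then gives $\alpha\langle v_0\rangle^2\le C$.

Proposition 9(ii) says that at some time in $\mathcal T$,
$$\int_{|w-v_0|>D}\frac{f_*}{|w-v_0|}\,dw\le\frac{Cr^2}\tau,\qquad\text{where }D=2rR_T\le Cr(h\tau)^{3/4}\le Ch^{-1/30}\le\ell.$$
By (16) and the energy bound, mass at least $\theta/2$ lies in $B_{\sqrt{2E/\theta}}\setminus B_\ell(v_0)$. So the integral is at least $c/\langle v_0\rangle$. Therefore
$$h\tau^{3/2}=\alpha\Big(\frac\tau{r^2}\Big)^{3/2}\le C\alpha\langle v_0\rangle^{3/2}\le C\alpha^{1/4}.$$
If $\tau=h^{-3/5}$, this reads $h^{1/10}\le C$, which is false for large $h$. Hence $\tau=t_0/3$, and (17) gives the claim. ∎

**Proof of Theorem B(a).** Constants now depend on $E$ and $H$. The energy and entropy bounds give $\int f\log_+f\le C$. Hence $\int_{\{f>N\}}f\le C/\log N$ for $N>1$. In particular, (16) holds at all times with $\theta=1/2$ and some $\ell=\ell(E,H)$.

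Let $\gamma(t)=t^{3/2}\log^{1/4}(e/t)$. Choose $t_0$ maximizing $\gamma(t)\|f(t)\|_\infty$ over $(0,1]$, and put $h=2\|f(t_0)\|_\infty$. Since $(3/2)^{3/2}<2$, we have $f\le h$ on $[2t_0/3,t_0]$.

If $h\le C/t_0$, then $h\gamma(t_0)\le C$. Otherwise we may assume $h/4\ge e/t_0$, and Lemma 10 gives
$$h\,t_0^{3/2}\le C\log^{-1/4}(e/t_0).$$
This proves the estimate for $t\le1$. Theorem A extends it to $t\ge1$. ∎

**Proof of Theorem C(a).** Let $t_*\in(0,1]$ be maximal such that (16) holds on $[0,t_*]$. The preceding argument, with $\gamma(t)=t^{3/2}$, gives $\|f(t)\|_\infty\le Ct^{-3/2}$ on $(0,t_*]$. By (4), $\|a(t)\|_\infty\le Ct^{-1/2}$. Then (5) gives
$$\Big|\int\phi\,(f(t)-f_0)\Big|\le C\|\nabla^2\phi\|_\infty\sqrt t\qquad(t\le t_*).\tag{18}$$
Take for $\phi$ a cutoff between $B_\ell(v)$ and $B_{2\ell}(v)$. We get
$$\sup_v\int_{B_\ell(v)}f(t_*)\le1-2\theta+C\sqrt{t_*}.$$
By maximality, $t_*\ge c$. Theorem A covers the times $t\ge t_*$. ∎

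**Proof of Theorem C(b).** Approximate $f_{\rm in}$ weakly by probability densities $f_0^k\in C_c^\infty$ with bounded second moments. Choose two distinct points in the support of $f_{\rm in}$, and call their distance $7\ell$. Every ball of radius $2\ell$ misses one of the two balls of radius $\ell$ centred at these points. So, for large $k$, part (a) and (18) apply uniformly to the corresponding smooth solutions $f^k$.

On compact subsets of $(0,\infty)\times\mathbb R^3$, the coefficients $A$ and $\nabla a$ are uniformly bounded. The matrix $A$ is also uniformly elliptic there. Indeed, $A\ge c\langle v\rangle^{-3}\mathrm{Id}$ with $c$ depending on mass, energy and entropy [4, Lemma 2.3], and the entropy is at most $\log\|f^k(t)\|_\infty$. The De Giorgi–Nash theorem [9] gives uniform local Hölder bounds for $f^k$.

Split the kernel $\Pi/|z|$ into a compactly supported part and a smooth part. The corresponding first part of $A$ inherits the local Hölder bound. The second is locally Lipschitz in $(t,v)$, by (5). Interior Schauder estimates [9] now give a subsequence that converges locally uniformly, together with $\partial_t$, $\nabla$ and $\nabla^2$. The energy bound gives tightness, so the coefficients converge and the limit $f$ solves (1) classically.

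The $L^\infty$ bound passes to the limit. So does (18), which identifies the initial datum.

Since $\|a(t)\|_\infty\le C(1+t^{-1/2})$ uniformly, the time-integrated form of (5) also passes to the limit for $\phi\in C_c^\infty$. Apply it to $1$, $v_i$ and $|v|^2$, each multiplied by a cutoff at scale $N$. Then $\mathcal L\phi$ is uniformly bounded and tends pointwise to $0$ as $N\to\infty$. Dominated convergence gives the conservation laws. ∎

## 7. Sharpness: proof of Theorem B(b)

The example is a narrow bump placed away from the bulk of the mass. Collisions within the bump conserve its energy, so it spreads only through collisions with the rest. Narrow bumps on a Maxwellian background were studied by other methods in [5].

Fix a probability density $\varphi\in C_c^\infty(B_1)$. For small $r>0$, let $\alpha=1/\log(1/r)$, $5\le L\le\alpha^{-1/2}$ and $v_0=Le_1$. Set
$$f_0(v)=(1-\alpha)\varphi(v)+\alpha r^{-3}\varphi\Big(\frac{v-v_0}r\Big).$$
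Then $\int f_0=1$, $\int|v|^2f_0\le3$ and $\int f_0\log f_0\le\int\varphi\log\varphi+3$.

By Theorem A and (4), the solution satisfies $f\le Cr^{-3}$ and $a\le C/r$ at all times. Let $G$ be the complement of $B_2(0)\cup B_{1/2}(v_0)$. Applying (5) to cutoff functions, we find for $t\le Lr^2$ that
$$\int_Gf\le CLr,\qquad\Big|\int_{B_{1/2}(v_0)}f-\alpha\Big|\le CLr.\tag{19}$$

Choose $0\le\phi\in C_c^\infty(B_2(v_0))$ equal to $|v-v_0|^2$ on $B_1(v_0)$, with $|\nabla^2\phi|\le C$. Then $\mathcal L\phi$ vanishes if both $v$ and $w$ lie in $B_1(v_0)$, or if both lie outside $B_2(v_0)$. Hence
$$\frac d{dt}\int\phi f\le C\int_{v\in B_2(v_0)}\int_{w\notin B_1(v_0)}\frac F{|z|}.$$
By (19), the pairs in this integral contribute as follows.

- Pairs with $w\in B_2(0)$ contribute at most $C(\alpha+Lr)/L$.
- Pairs with $w\in G$ and $v\in B_{1/2}(v_0)$ have $|z|\ge1/2$, and contribute at most $CLr$.
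- Pairs with $v,w\in G$ contribute at most $Cr^{-1}(Lr)^{5/3}$, by (4).

For small $r$, the total is at most $C\alpha/L$. So at time $t=Lr^2$ we have $\int\phi f\le C\alpha r^2$. By (19) and Chebyshev's inequality, a ball $B_{Cr}(v_0)$ then carries mass at least $\alpha/2$. Thus
$$\sup_{B_1(v_0)}f(t)\ge c\,\alpha r^{-3}=c\,\alpha L^{3/2}t^{-3/2}.$$

Take either $L=\alpha^{-1/2}$ or $L=5$. In both cases $t=Lr^2$ takes every small positive value as $r$ varies, and $\alpha\log(1/t)\to2$ as $r\to0$.

The first choice gives the lower bound $c\,t^{-3/2}\log^{-1/4}(1/t)$, at a point with $|v|^2\le(L+1)^2\le\log(1/t)$. The second gives $c\,t^{-3/2}/\log(1/t)$, with $f_0$ supported in $B_6$. ∎
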